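\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{{\mathrm e}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}

\title[Counting lattice points in high dimension]{Local Euler-Maclaurin estimates and the threshold for counting lattice points in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\p\subset\R^d$ be a polytope, symmetric about a point of $\frac12\Z^d$, defined by an integer matrix whose rows and columns have $\ell^1$-norm at most $D$, where $12\leq D\leq d$. We determine how large a ball $\p$ must contain for its lattice points to be approximately countable in polynomial time. There is a fully polynomial randomized approximation scheme when the radius is at least $\exp(C\sqrt{\log d\,\log D})$, and approximation is NP-hard at radius $\exp(c\sqrt{\log d\,\log D})$. For totally unimodular matrices, radius $(D\log d)^C$ suffices. The classical condition of Kannan and Vempala asks for a radius of order at least $d$. The algorithm rests on a discrete form of Pr\'ekopa's theorem: away from certain faces of high codimension, a Gaussian smoothing of the lattice points of a polyhedron is log-concave up to a very small error.
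\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\p\subset\R^d$ be a polytope given by inequalities $Ax\leq b$ with $A$ integral, and suppose that $\p$ contains a Euclidean ball of radius $t$. This article is about computing the number of lattice points
$$
Z=|\p\cap\Z^d|,
$$
and more generally Riemann sums over $\p$, when the dimension is large and $t$ is much smaller than $d$.

For a fixed rational polytope dilated by a large factor, the local Euler-Maclaurin expansion of N. Berline and M. Vergne \cite{BV07,BV15} expresses such sums through integrals over the faces. The cube $[-t,t]^d$, with $t$ an integer, shows what happens when $d$ grows:
\begin{equation}\label{eq:cube}
\frac{Z}{\operatorname{vol}\p}=\Bigl(1+\frac1{2t}\Bigr)^d=1+\frac d{2t}+\binom d2\frac1{4t^2}+\cdots.
\end{equation}
The expansion parameter is $d/t$. Above the scale $t=d$, R. Kannan and S. Vempala \cite{KV} showed that $Z$ can be approximated by volume algorithms, provided $t$ is at least a constant times $d\sqrt{\log m}$, where $m$ is the number of facets. Far below this scale the volume is wrong by an exponential factor, and no bounded number of further terms repairs it.

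\bigskip

We show that the true computational threshold can be much lower. Let $D$ bound the $\ell^1$-norms of the rows and columns of $A$, with $12\leq D\leq d$, and assume that the system is symmetric about a point of $\frac12\Z^d$. If
\begin{equation}\label{eq:upper}
t\geq\exp\bigl(C\sqrt{\log d\,\log D}\bigr),
\end{equation}
then $Z$ can be computed within a factor $1\pm\epsilon$ by a randomized algorithm, in time polynomial in the input size and $1/\epsilon$ (Corollary \ref{cor:main}). On the other hand, for polytopes which are only known to satisfy
\begin{equation}\label{eq:lower}
t\geq\exp\bigl(c\sqrt{\log d\,\log D}\bigr),
\end{equation}
it is NP-hard to compute $Z$ even within a factor $2^{\sqrt d}$ (Theorem \ref{th:hard}). Here $c,C>0$ are absolute constants. For bounded $D$ the threshold is $\exp(\Theta(\sqrt{\log d}))$, which is smaller than every power of $d$ and larger than every power of $\log d$.

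The general statement, Theorem \ref{th:main}, takes the minors of $A$ into account. If $A$ is totally unimodular, it asks only for $t\geq(D\log d)^C$. It applies to integer Lipschitz functions on an arbitrary connected graph and, after reflection, to sparse packing systems. The symmetry assumption cannot be dropped: without it, the problem is hard at radius $d^\alpha$ for every $\alpha<1$, already for $D=12$ (Proposition \ref{prop:nonsym}).

\bigskip

Here is an outline of the proof. We convolve the counting measure of $\p\cap\Z^d$ with a Gaussian of width $\sigma$, where $1\ll\sigma\ll t$. If the sum were an integral, the result would be log-concave by Pr\'ekopa's theorem. The Euler-Maclaurin corrections are small near each face, although their total effect is exponentially large. The difficulty is that Pr\'ekopa's theorem leaves no room for an error along a face, where the logarithm of the integral is essentially flat.

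In the formula of Berline and Vergne, however, the term attached to a face is built from the transverse cone alone. So the correction varies only in normal directions, and in those directions the logarithm of the integral is strictly concave. Section \ref{sec:local} makes this quantitative and shows that the concavity absorbs the correction.

Since $A$ is sparse, the smoothed function factors near each point over the connected groups of nearly tight inequalities. It is therefore essentially log-concave on a convex set where these groups have small rank (Theorem \ref{th:concave}). This part does not use symmetry. We then use symmetry, together with the same log-concavity, to show that groups of large rank are rare. The count is thereby reduced to volumes of convex bodies.

The lower bound comes from periodic terms, the analogues of the step-polynomial coefficients of \cite{BV15}. A chain of $\ell$ inequalities produces a term of period about $D^\ell$ and relative size $D^{-O(\ell^2)}$. If there is room for $D^{O(\ell^2)}$ copies of the chain, this term takes over and encodes a Boolean variable.

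\bigskip

Several earlier works are close to this one. Comparison with volumes was used for contingency tables in \cite{DKM}. A. Barvinok and J. Hartigan \cite{BH} obtained Gaussian approximations under analytic conditions on the polytope. For sparse systems, weighted or smoothed counts are approximated in \cite{BR,BarS}, and exact algorithms of exponential complexity are given in \cite{GMZ}. Barvinok \cite{BarT} computes certain theta series by rewriting them as log-concave integrals, and smoothing a lattice by a Gaussian is a standard device \cite{MR}. The discrete Pr\'ekopa-Leindler inequalities of \cite{KL,IYZ} round the midpoint or enlarge a set by a unit cube, which in our range can change a count by an exponential factor. We know of no earlier approximation scheme for the class of polytopes considered here at radius $d^{o(1)}$.

We do not determine the best constants in (\ref{eq:upper}) and (\ref{eq:lower}). Nor do we know whether the factor $\log d$ is needed in the totally unimodular case.

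\section{Notations and basic facts}

\subsection{Systems of inequalities}\label{sub:systems}
A \emph{system} is a finite set $E$ of inequalities $\la a_e,x\ra\leq b_e$ on $\R^d$, with $a_e\in\Z^d\setminus\{0\}$ and $b_e$ rational. The unit normal and the signed distance to the hyperplane are
$$
n_e=\frac{a_e}{|a_e|},\qquad \delta_e(x)=\frac{b_e-\la a_e,x\ra}{|a_e|}.
$$
We write $\Delta_k$ for the largest absolute value of a minor of order at most $k$ of $A=(a_{ei})$. We assume $d\geq3$ and $D\geq2$.

\begin{definition}
The system has \emph{degree at most $D$} if $\sum_i|a_{ei}|\leq D$ for every $e$ and $\sum_e|a_{ei}|\leq D$ for every $i$. It is \emph{symmetric} if it is invariant under the reflection about a point of $\frac12\Z^d$.
\end{definition}

Two inequalities are \emph{adjacent} if they share a variable. The rank and the independence of a subset of $E$ are those of its normals.

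A connected set of rank $r$ contains a connected independent subset of each size $j\leq r$. Indeed, if a connected independent subset $F$ does not span, follow a path from $F$ up to the first inequality outside its span. The preceding inequality involves only variables of $F$, so the new one is adjacent to $F$. In particular, a connected set of rank $r$ involves at most $Dr$ variables and has at most $D^2r$ elements.

We have $|E|\leq Dd$, and the adjacency graph has degree less than $D^2$. By the usual count of subtrees, $E$ has at most $Dd(3D^2)^j$ connected subsets of size $j$.

\subsection{Log-concave measures}
We use three classical results.

Log-concavity of measures is preserved by linear images and convolutions, and $\mu(\frac12(X+Y))^2\geq\mu(X)\mu(Y)$ for log-concave $\mu$ and convex sets $X,Y$ \cite{Pre}. If $\mu$ is even, it follows that
\begin{equation}\label{eq:anderson}
\mu(X)\leq\mu\bigl(\tfrac12(X-X)\bigr).
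\end{equation}

If $\nu$ is a Gaussian law of covariance $\sigma^2\mathrm{Id}$ conditioned on a convex set, then for every Lipschitz function $\phi$ we have \cite{BL}
\begin{equation}\label{eq:BL}
\operatorname{Var}_\nu\phi\leq\sigma^2\int|\nabla\phi|^2\,d\nu.
\end{equation}

Finally, let a convex body be given by a weak membership oracle, and suppose that it lies between concentric balls of radii $1$ and $R$. Then its volume can be approximated within $1\pm\epsilon$, and it can be sampled within total variation $\epsilon$, in randomized time polynomial in $d$, $\log R$ and $1/\epsilon$ \cite{DFK}. As usual with these algorithms, real numbers are handled with polynomially many digits.

\subsection{Scales}\label{sub:scales}
All lengths are powers of one large integer $L$:
$$
\sigma=L^K,\qquad s=\sigma^{3/4},\qquad r_0=\sigma\sqrt L,\qquad \rho=\sigma L^3.
$$
We write $X\lesssim Y$ for $X\leq L^CY$, where $C$ is absolute and \emph{does not depend on $K$}. The absolute constant $K$ is chosen so that $\sigma^{1/4}$ dominates the finitely many powers $L^C$ which occur. Then we assume $L\geq L_0$, for a sufficiently large absolute constant $L_0$.

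A quantity is \emph{negligible} if it is $O(\e^{-cL^3})$ for some absolute $c>0$. It remains so after multiplication by $\e^{O(L^2)}$.

\section{Gaussian sums over a polyhedron of small dimension}\label{sec:local}

In this section, $\q\subseteq\R^n$ is defined by at most $L$ inequalities, $n\leq L$, and all minors of the matrix have absolute value at most $L$. We assume that $\q$ contains a ball of radius $\sigma$, and we take a point $y$ with $\dist(y,\q)\leq\sigma L$. Put
$$
\gamma(x)=\e^{-|x-y|^2/2\sigma^2},\qquad S(g)=\sum_{x\in\q\cap\Z^n}g(x),\qquad I(g)=\int_\q g(x)\,dx.
$$
Let $\nu$ be the probability measure $\gamma\,dx/I(\gamma)$ on $\q$.

By Lemma \ref{lem:linear}, $\q$ contains a ball of radius $\sigma$ whose center $o$ satisfies $|o-y|\lesssim\sigma$. Shrinking this ball toward the point of $\q$ nearest to $y$, we find in $\q$ a ball of radius $\sqrt n$ lying within $\sigma(L+1)$ of $y$. Hence
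\begin{equation}\label{eq:mass}
S(\gamma)\geq\e^{-L^2},\qquad I(\gamma)\geq\e^{-L^2}.
\end{equation}
Let $\Omega$ be the ball of radius $\sigma L^2$ about $y$. The exterior of $\Omega$ contributes a negligible amount to every sum and integral below. Moving a point of $\Omega$ by a distance $\lesssim s$ changes $\gamma$ by a factor at most $2$.

The letter $V$ denotes a subspace spanned by some of the normals. We set
$$
U_V(u)=\{x:\ \delta_e(x)\leq u\text{ for some $e$ with }n_e\notin V\},\qquad p(V)=\nu(U_V(2s)).
$$
Note that $p(V)$ does not increase when $V$ grows.

\subsection{Euler-Maclaurin estimates}

\begin{lemma}\label{lem:first}
Let $g$ satisfy $|g|+s|\nabla g|\lesssim(1+|x-y|/\sigma)^3\gamma$. Then $|S(g)-I(g)|\lesssim I(\gamma)/s$. If $g$ is supported in $U_V(s)$, then, up to a negligible term,
$$
|S(g)-I(g)|\lesssim p(V)I(\gamma)/s.
$$
\end{lemma}
\begin{proof}
Let $\theta=\sqrt n/\sigma$ and $\q^\pm=o+(1\pm\theta)(\q-o)$. The union of the unit cubes centered at the lattice points of $\q$ lies between $\q^-$ and $\q^+$. Put $U=U_V(s+\sqrt n)\cap\Omega$. Comparing $g$ on each cube with its value at the center, we get, up to a negligible term,
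$$
|S(g)-I(g)|\lesssim\frac1s\int_{\q\cap U}\gamma+\int_{(\q^+\setminus\q^-)\cap U}\gamma.
$$
The first integral is at most $p(V)I(\gamma)$.

For the second, apply the homotheties with center $o$ and ratios $(\frac{1-\theta}{1+\theta})^j$, for $1\leq j\leq s/L^C$. They send $\q^+\setminus\q^-$ to disjoint subsets of $\q$. For suitable $C$, they move the points of $\Omega$ by at most $s/2$, and their Jacobians are at least $\frac12$. So the images of $(\q^+\setminus\q^-)\cap U$ lie in $\q\cap U_V(2s)$, and each carries at least a quarter of the original mass. The second integral is therefore $\lesssim p(V)I(\gamma)/s$.

Without the support condition, the same proof applies with $U=\Omega$.
\end{proof}

Let $N=L^3$. Choose a smooth function $\chi$ on $\R$, equal to $0$ on $]-\infty,0]$ and to $1$ on $[1,\infty[$, with $|\chi^{(j)}|\leq(CN)^j$ for $0\leq j\leq N+1$. One obtains it by convolving a step function with $N+1$ bumps of width of order $1/N$. Put
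$$
\psi=\prod_{n_e\notin V}\chi(\delta_e/s).
$$

\begin{lemma}\label{lem:tangent}
Let $v\in V^\perp$ be a unit vector, and let $g$ be a derivative of $\gamma$ of order at most $2$ in unit directions. Then $I(\partial_v(\psi g))=0$, and $S(\partial_v(\psi g))$ is negligible.
\end{lemma}
\begin{proof}
Because of the factor $\psi$, we may replace $\q$ by the polyhedron defined by the inequalities with $n_e\in V$. It is invariant under $V^\perp$, so the integral vanishes.

For the sum, Lemma \ref{lem:linear} allows us to replace $v$ by an integer vector $z\in V^\perp$ with $|z|\lesssim1$. We sum along the progressions $x+\Z z$. For a rapidly decreasing smooth function $G$, the Euler-Maclaurin formula on the whole line gives
$$
\Bigl|\sum_{j\in\Z}G'(j)\Bigr|\leq\int_\R|G^{(N+1)}|.
$$
The standard bound on Hermite functions gives $|\partial_z^j\gamma|\leq(C|z|\sqrt j/\sigma)^j\gamma^{1/2}$, and likewise for mixed derivatives. By Leibniz's rule, $|\partial_z^{N+1}(\psi g)|\leq(L^C/s)^N\gamma^{1/2}$. The total is at most $(C\sigma)^n(L^C/s)^N$, which is negligible.
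\end{proof}

For $T=S$ or $T=I$, let $H_T$ be $-\sigma^2$ times the Hessian of $\log T(\gamma)$ with respect to $y$:
$$
H_T(v,w)=\sigma^2\Bigl(\frac{T(\partial_v\gamma)\,T(\partial_w\gamma)}{T(\gamma)^2}-\frac{T(\partial_v\partial_w\gamma)}{T(\gamma)}\Bigr).
$$
The next lemma is the form of locality that we need. The correction in a direction $v$ is controlled by the inequalities whose hyperplanes are not parallel to $v$.

\begin{lemma}\label{lem:error}
For unit vectors $v\in V^\perp$ and $w\in\R^n$ we have, up to a negligible term,
$$
|H_S(v,w)-H_I(v,w)|\lesssim\sigma^{-1/2}p(V).
$$
\end{lemma}
\begin{proof}
Put $g_0=\gamma$, $g_1=\sigma\partial_w\gamma$ and $h_j=s\,\partial_v((1-\psi)g_j)$. By Lemma \ref{lem:tangent} and (\ref{eq:mass}), up to a negligible term,
$$
H_T(v,w)=\frac\sigma s\Bigl(\frac{T(h_0)T(g_1)}{T(g_0)^2}-\frac{T(h_1)}{T(g_0)}\Bigr).
$$
Lemma \ref{lem:first} applies to these four functions, and $h_j$ is supported in $U_V(s)$. After division by $I(\gamma)$, and up to negligible terms, we therefore have
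\begin{align*}
|I(g_j)|&\lesssim1,& |S(g_j)-I(g_j)|&\lesssim1/s,\\
|I(h_j)|&\lesssim p(V),& |S(h_j)-I(h_j)|&\lesssim p(V)/s.
\end{align*}
The difference of the two forms is thus $\lesssim\sigma s^{-2}p(V)=\sigma^{-1/2}p(V)$.
\end{proof}

\subsection{Strict concavity in the normal directions}
For Lipschitz functions on $\q$, put
$$
\mathcal B(\phi,\phi')=\int\la\nabla\phi,\nabla\phi'\ra\,d\nu-\sigma^{-2}\operatorname{Cov}_\nu(\phi,\phi').
$$
This form is nonnegative by (\ref{eq:BL}). Its restriction to linear functions is $H_I$, so $H_I\geq0$.

\begin{lemma}\label{lem:strict}
If $p(V)>\e^{-L^2}$, there is an inequality $e$ with $n_e\notin V$ such that
$$
H_I(v,v)\gtrsim p(V)\,\la n_e,v\ra^2\qquad\text{for all }v\in\R^n.
$$
\end{lemma}
\begin{proof}
Among inequalities with the same unit normal we keep only the strongest. This changes neither $\q$ nor $p=p(V)$. Since the $a_e$ are integer vectors of length $\lesssim1$, there is then $s'\leq s$ with $s'\gtrsim s$ such that $s(1-\la n_e,n_{e'}\ra)\geq s'$ whenever $e\neq e'$. Let $\Sigma_e$ be the part of the hyperplane $\delta_e=0$ on which $\delta_{e'}\geq s'$ for all $e'\neq e$. Let $m_e=I(\gamma)^{-1}\int_{\Sigma_e}\gamma$, the integral being taken for Euclidean surface measure.

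We first show that $m_e\gtrsim p/s$ for some $e$ with $n_e\notin V$. There is $e_0$ with $n_{e_0}\notin V$ such that the set $X=\q\cap\Omega\cap\{\delta_{e_0}\leq2s\}$ has $\nu(X)\gtrsim p$. By Lemma \ref{lem:linear}, there is a unit vector $z\in V^\perp$ with $\la n_{e_0},z\ra\gtrsim1$. We move each point of $X$ in three steps.
\begin{enumerate}
\item Apply the homothety with center $o$ and ratio $1-s/\sigma$. Now all the $\delta_e$ are at least $s$, and $\delta_{e_0}\lesssim s$.
\item Move in the direction $z$ as long as all the $\delta_e$ remain at least $s$. The motion stops after a distance $\lesssim s$, at a point where $\delta_e=s$ for some $e$ with $\la n_e,z\ra>0$. In particular $n_e\notin V$.
\item Add $sn_e$. By the choice of $s'$, the point reached lies in $\Sigma_e$.
\end{enumerate}
The total displacement is $\lesssim s$, and the homothety has Jacobian at least $\frac12$. So the points which arrive on a given $\Sigma_e$ have measure $\lesssim s\,m_e$. The claim follows. Fix such an $e$.

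On $\q$, let $\omega=\min(1,\min_{e'\neq e}\delta_{e'}/s')$ and
$$
\phi_1=\omega\,(1-\delta_e/s')_+,\qquad \phi_2=\omega\,\min(\delta_e/s',\,1-\delta_e/s')_+.
$$
Both functions are supported in $U_V(s)$ and have Lipschitz constant $\lesssim1/s$. We have $\int\phi_1\,d\nu\leq p$. The points $x-un_e$, with $x\in\Sigma_e$ and $s'/4\leq u\leq s'/2$, show that $\int\phi_2\,d\nu\gtrsim p$. Hence $\phi=\phi_1-\lambda\phi_2$ has mean zero for some $0\leq\lambda\lesssim1$, and
$$
\mathcal B(\phi,\phi)\leq\int|\nabla\phi|^2\,d\nu\lesssim p/s^2.
$$
The function $\phi$ equals $\omega$ on the facet $\delta_e=0$ and vanishes on the other facets. Integration by parts gives
$$
\mathcal B(\la v,\cdot\ra,\phi)=\frac{I(\partial_v(\phi\gamma))}{I(\gamma)}
=\frac{\la n_e,v\ra}{I(\gamma)}\int_{\q\cap\{\delta_e=0\}}\omega\gamma.
$$
This has absolute value at least $m_e|\la n_e,v\ra|$. The Cauchy-Schwarz inequality for $\mathcal B$ now yields
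$H_I(v,v)\gtrsim\la n_e,v\ra^2m_e^2s^2/p\gtrsim p\la n_e,v\ra^2$.
\end{proof}

\subsection{Log-concavity of the Gaussian sum}

\begin{theorem}\label{th:local}
The function $y\mapsto\log S(\gamma)$ has the following properties.

\noindent(i) The eigenvalues of its Hessian are at most $L^C\e^{-L^2}$.

\noindent(ii) Its derivatives of order $1$, $2$ or $3$ in unit directions are negligible if one of the directions is orthogonal to all the normals.
\end{theorem}
\begin{proof}
Start with $V_0=\{0\}$. As long as $p_i=p(V_{i-1})$ exceeds $\e^{-L^2}$, let $e_i$ be given by Lemma \ref{lem:strict} and put $V_i=V_{i-1}+\R n_{e_i}$. The process stops at a subspace $V_r$ with $p(V_r)\leq\e^{-L^2}$, and $p_1\geq\dots\geq p_r$.

Let $(z_i)$ be the basis of $V_r$ dual to $(n_{e_i})$. Then $z_i\in V_{i-1}^\perp$, and $|z_i|\lesssim1$ by Lemma \ref{lem:linear}. Lemma \ref{lem:error} gives
$$
|(H_S-H_I)(z_i,z_j)|\lesssim\sigma^{-1/2}p_{\max(i,j)}\leq\sigma^{-1/2}\sqrt{p_ip_j}.
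$$
Write a unit vector as $v=v_0+\sum_iu_iz_i$, with $v_0\in V_r^\perp$ and $u_i=\la n_{e_i},v\ra$. Apply Lemma \ref{lem:error} with $V=V_r$ to the terms which contain $v_0$. We obtain
$$
|(H_S-H_I)(v,v)|\lesssim\sigma^{-1/2}\max_ip_iu_i^2+\e^{-L^2}.
$$
On the other hand, $H_I(v,v)\gtrsim\max_ip_iu_i^2$. By the choice of $K$, this absorbs the first term, which proves (i).

For (ii), let $V$ be spanned by all the normals, so that $\psi=1$. Each term of the logarithmic derivative has a factor which is negligible by Lemma \ref{lem:tangent}. The other factors are $\e^{O(L^2)}$ by (\ref{eq:mass}).
\end{proof}

\section{Smoothing the lattice points of a polyhedron in any dimension}

We truncate the Gaussian so that distant inequalities have no effect at all. Fix an even piecewise polynomial function $\chi_0$ of class $C^3$, with values in $[0,1]$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Let $\kappa$ be the probability density on $\R$ proportional to $\e^{-u^2/2\sigma^2}\chi_0(u/\sigma L^2)$. For a vector, put $\kappa(x)=\prod_i\kappa(x_i)$. The truncation takes place outside $\Omega$, so Theorem \ref{th:local} holds with $\kappa(y-x)$ in place of $\gamma(x)$.

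Let $\p\subseteq\R^d$ be defined by a system $E$ of degree at most $D$, and let
$$
f(y)=\sum_{x\in\p\cap\Z^d}\kappa(y-x).
$$
We fix $k\geq1$ and assume
\begin{equation}\label{eq:L}
L\geq\max(L_0,\ D^2k,\ \Delta_k,\ 10\log d).
\end{equation}

\begin{definition}
The \emph{regular region} $G$ is the convex set of points $y\in\p+[-r_0,r_0]^d$ such that
$\sum_{e\in F}\delta_e(y)\geq k\rho$
for every connected independent set $F\subseteq E$ with $k$ elements.
\end{definition}

Since $|\la n_e,u\ra|\leq\sqrt D\,\|u\|_\infty$, we have $\delta_e\geq-\rho$ on $\p+[-r_0,r_0]^d$.

\begin{theorem}\label{th:concave}
Assume (\ref{eq:L}), and assume that $\p$ contains a ball of radius $\sigma$. There is a concave function $\Psi$ on $G$ with the following properties.

\noindent(i) $|\log f-\Psi|\leq\e^{-L/2}$ and $|\Psi|\leq3dL^2$.

\noindent(ii) $\Psi$ is constant on any segment parallel to the $i$-th axis on which $\delta_e\geq\rho$ for all inequalities involving $x_i$. It vanishes where $\delta_e\geq\rho$ for all $e$.

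\noindent(iii) If the system is symmetric, then $G$ and $\Psi$ have the same symmetry.

\noindent(iv) For $y\in G$, one can compute $f(y)$ and $\Psi(y)$, and draw $x\in\p\cap\Z^d$ with probability $\kappa(y-x)/f(y)$, in time polynomial in $L^k$, the input size and the number of digits required.
\end{theorem}
\begin{proof}
For $J\subseteq E$, let $f_J$ be defined like $f$, using only the inequalities of $J$. Thus $f_\emptyset(y)=\prod_i\vartheta(y_i)$, where $\vartheta(u)=\sum_{x\in\Z}\kappa(u-x)$. The periodic function $\vartheta$ has mean $1$. By Theorem \ref{th:local}(ii) with no inequalities, $\log\vartheta$ and its first two derivatives are negligible.

Let $F$ be connected of rank less than $k$. It has at most $L$ elements and involves at most $L$ variables. For $y\in G$, every subset of $F$, considered as a system in these variables, satisfies the hypotheses of Section \ref{sec:local}, because $\sqrt L\,r_0=\sigma L$.

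For $y\in G$, let $T(y)=\{e:\delta_e(y)<\rho\}$. By the definition of $G$ and Subsection \ref{sub:systems}, every component of $T(y)$ has rank less than $k$. An inequality with $\delta_e(y)\geq\rho/2$ holds at every $x$ with $\kappa(y-x)\neq0$. So near $y$, the function $f$ is a product of one factor for each component of $T(y)$, in disjoint sets of variables, and of one factor $\vartheta$ for each remaining variable.

Theorem \ref{th:local} applies to each factor. It leaves a tiny positive curvature, which we must remove, since $G$ may be unbounded. We use M\"obius inversion, as in cluster expansions. Put
$$
w_F=\sum_{J\subseteq F}(-1)^{|F\setminus J|}\log f_J.
$$
For nonempty $F$, this function depends only on the variables of $F$. It vanishes if $F$ is disconnected, and it vanishes where $\delta_e\geq\rho/2$ for some $e\in F$. Hence, on $G$,
$$
\log f=\log f_\emptyset+\sum_Fw_F,
$$
where $F$ runs over the nonempty connected sets of rank less than $k$. Let $\pi_F$ be the orthogonal projection on the span $V_F$ of the normals of $F$. With the same range of $F$, define
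$$
\Phi=\sum_Fw_F\circ\pi_F,\qquad \Psi=\Phi-\e^{-2L}\sum_{e\in E}(\rho-\delta_e)_+^2.
$$
As $\delta_e\circ\pi_F=\delta_e$ for $e\in F$, only the sets $F\subseteq T(y)$ contribute near $y$. Properties (ii) and (iii) follow.

We compare $w_F\circ\pi_F$ with $w_F$, working in the variables of $F$. The function $w_F$ is periodic under the integer vectors of $V_F^\perp$. By Lemma \ref{lem:linear}, $y-\pi_Fy$ is at distance $\lesssim1$ from such a vector. The hypotheses of Section \ref{sec:local} are invariant under translation of $y$ along $V_F^\perp$. By Theorem \ref{th:local}(ii), the values and Hessians of $w_F$ at $y$ and at $\pi_Fy$ therefore differ negligibly, and these Hessians are negligible when one argument lies in $V_F^\perp$. So $w_F\circ\pi_F$ and $w_F$ have the same value and Hessian at $y$, up to negligible terms.

A component of $T(y)$ has at most $2^L$ subsets. It follows that $|\log f-\Psi|\leq d\e^{-L}\leq\e^{-L/2}$. By (\ref{eq:mass}), each factor of $f$ has a logarithm of absolute value at most $2L^2$. This gives (i).

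The Hessian of $\Phi$ at $y$ has one block for each component $J$ of $T(y)$. This block vanishes exactly on $V_J^\perp$. By the comparison above and Theorem \ref{th:local}(i), its eigenvalues are at most $L^C\e^{-L^2}$. Lemma \ref{lem:linear} gives $|\pi_Jv|^2\lesssim\sum_{e\in J}\la n_e,v\ra^2$. Therefore
$$
\partial_v^2\Phi(y)\leq\e^{-2L}\sum_{e\in T(y)}\la n_e,v\ra^2.
$$
So the function $\Psi$, which is $C^1$ and piecewise $C^2$, is concave on $G$.

For (iv), fix a component $J$ of $T(y)$. Any subset of its inequalities depends on $x$ only through fewer than $k$ of the forms $\la a_e,x\ra$. Each form takes $L^{O(1)}$ values on the lattice points in the support of the kernel. Adding the variables one at a time and recording the partial values of these forms, we compute the corresponding sum, and sample from it, in $L^{O(k)}$ operations.

To compute $\Phi$, group the subsets $F\subseteq J$ by their span. There are at most $L^k$ spans $V$. The sums $w_V=\sum_{V_F=V}w_F$ are determined by the triangular system
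$$
\sum_{V'\subseteq V}w_{V'}=\log f_{\{e\in J:\ n_e\in V\}},
$$
and we evaluate each $w_V$, $V\neq\{0\}$, at the projection of $y$ on $V$.
\end{proof}

\section{Counting the lattice points of a symmetric polytope}

\subsection{Groups of large rank are rare}
Let $\p$ be a polytope defined by a symmetric system of degree at most $D$. We assume (\ref{eq:L}), together with $L^k\geq d$, and we assume that $\p$ contains a ball of radius
$$
t\geq\sigma L^{12}.
$$
We move the origin to the center of symmetry. The lattice becomes a symmetric translate of $\Z^d$, to which the preceding section applies equally. The inequalities come in opposite pairs $|\la n_e,x\ra|\leq\beta_e$, with $\beta_e\geq t$. Put $\tau=2L\rho$.

Call an independent set $B\subseteq E$ \emph{admissible} if each of its components has at least $k$ elements. The empty set is admissible. By Subsection \ref{sub:systems},
\begin{equation}\label{eq:entropy}
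\sum_{B\text{ admissible}}L^{-3|B|}\leq\exp\Bigl(\sum_{j\geq k}Dd\,(3D^2)^jL^{-3j}\Bigr)\leq2.
\end{equation}

For a lattice point $x\in\p$, consider the set of $e$ with $|\la n_e,x\ra|\geq\beta_e-\tau/2$. In each of its components of rank at least $k$, choose a connected basis by a fixed greedy rule. The union $B(x)$ of these bases is admissible. Let $Z_B$ be the number of lattice points with $B(x)=B$, so that $Z=\sum_BZ_B$.

For admissible $B$, let $\bar B$ be the set of all inequalities whose normal lies in the span of $B$. The symmetric system $E\setminus\bar B$ defines a polyhedron $\p^B\supseteq\p$. Let $f^B$, $G^B$, $\Psi^B$ be the objects attached to it by Theorem \ref{th:concave}. Define
$$
\mu_B=\e^{\Psi^B(y)}\,dy\quad\text{on }G^B\cap2\p.
$$
This is an even log-concave measure. We have
\begin{equation}\label{eq:cubes}
x+[-r_0,r_0]^d\subseteq G^B\cap2\p\qquad\text{whenever }B(x)=B.
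\end{equation}
Indeed, a connected independent $k$-subset of $E\setminus\bar B$ contains some $e$ with $\delta_e(x)>\tau/2$, since otherwise it would lie in $\bar B$. On the cube, the sum of its distances is then at least $\tau/2-k\rho\geq k\rho$.

The next proof is a Peierls argument, with symmetry and log-concavity in place of a local modification of the lattice point.

\begin{proposition}\label{prop:peierls}
For admissible $B$ with $|B|=r$, we have
$$
\mu_B(\R^d)\leq2\cdot9^rZ,\qquad Z_B\leq L^{-6r}Z.
$$
\end{proposition}
\begin{proof}
Let $Y=\{y:|\la n_e,y\ra|\leq\beta_e/2\text{ for all }e\in\bar B\}$. If $y\in Y$, every lattice point which contributes to $f^B(y)$ belongs to $\p$. Hence $\mu_B(Y)\leq2Z$.

The set $Y$ is a cylinder over a symmetric convex body of dimension $r$, and $2\p\subseteq4Y$. By the usual volume argument, $2\p$ is covered by $9^r$ translates of $Y$. Now (\ref{eq:anderson}) gives the first inequality.

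For the second we may assume $r\geq1$. Put $c_0=\int_{-r_0}^{r_0}\kappa$. Then $c_0\geq1-\e^{-L/3}$, so $c_0^d\geq0.9$. By (\ref{eq:cubes}),
$$
Z_B\leq2\,\mu_B\bigl\{y:\ \bigl||\la n_e,y\ra|-\beta_e\bigr|\leq\tau\text{ for all }e\in B\bigr\}.
$$
Split this set according to the $2^r$ signs and the $9^r$ translates of $Y$, and apply (\ref{eq:anderson}) to each convex piece. With $X=\{y:|\la n_e,y\ra|\leq\tau\text{ for all }e\in B\}$, we obtain
\begin{equation}\label{eq:centered}
Z_B\leq2\cdot18^r\mu_B(X\cap Y)\leq4\cdot18^r\,\bar\mu(X)\,Z,
\end{equation}
where $\bar\mu$ is $\mu_B$ conditioned on $Y$. The support of $\bar\mu$ is $G^B\cap Y$, since this set lies in $2\p$.

We claim that translating $\bar\mu$ by $\tau$ along the $i$-th axis changes its density by at most
$$
\eta=24D\tau/t
$$
in $L^1$ norm. Put $\beta'_e=\beta_e/2$ for $e\in\bar B$ and $\beta'_e=\beta_e$ otherwise. Under $\bar\mu$, the variable $\la n_e,y\ra$ is at most $\beta'_e+\rho$. Its density is even and log-concave, hence nonincreasing on $[0,\infty[$. So it exceeds $\beta'_e-2\tau$ with probability at most $12\tau/t$.

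Suppose that this happens for none of the at most $D$ inequalities involving $x_i$. Then the translated point is still in $Y$ and in $\p^B+[-r_0,r_0]^d$. It is also in $G^B$: any defining sum which has changed contains a term at least $\tau$, so it is at least $\tau-k\rho\geq k\rho$. By Theorem \ref{th:concave}(ii), the density is the same at the two points. This proves the claim.

Let $A_B$ be the matrix with rows $a_e$, $e\in B$, and let $M$ be an invertible submatrix formed by $r$ of its columns. Put $\xi=M^{-1}A_By\in\R^r$. Translating $y$ along the axis of one of these columns translates the corresponding coordinate of $\xi$ by the same amount. Let $\zeta$ be independent of $\xi$ and uniform on $[0,\tau]^r$. By Lemma \ref{lem:smallball}, the density of $\xi+\zeta$ is at most $(2\eta/\tau)^r$.

If $y\in X$, then $M(\xi+\zeta)\in[-2D\tau,2D\tau]^r$. As $|\det M|\geq1$, we get $\bar\mu(X)\leq(8D\eta)^r$. Since $D^2\leq L$ and $\tau/t\leq2L^{-8}$, (\ref{eq:centered}) gives
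$Z_B\leq4\,(7000\,L^{-7})^rZ\leq L^{-6r}Z$.
\end{proof}

\subsection{The approximation scheme}

\begin{theorem}\label{th:main}
There are an absolute constant $C$ and a randomized algorithm with the following property. Its input is a symmetric system of degree at most $D$ defining a polytope $\p\subset\R^d$, integers $k\geq1$ and $\Delta\geq\Delta_k$, and $\epsilon\in\,]0,1[$. If $\p$ contains a ball of radius
$$
\bigl(D\,\Delta\,d^{1/k}\log d\bigr)^C,
$$
then, with probability at least $3/4$, the algorithm returns $|\p\cap\Z^d|$ within a factor $1\pm\epsilon$. It can also draw a point of $\p\cap\Z^d$ whose law is within total variation $\epsilon$ of uniform. The running time is polynomial in the input size, $D$, $\Delta$ and $1/\epsilon$.
\end{theorem}
\begin{proof}
Take $L=\lceil(D\Delta d^{1/k}\log d)^{C_0}\rceil$ with $C_0$ large, and replace $k$ by the least positive integer with $L^k\geq d$. This does not increase $k$, and now $k\leq1+\log d$ and $L^k\leq dL$. For $C$ large, all the assumptions of the previous subsection hold.

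Let $\epsilon'=\epsilon/10$. We retain the admissible sets with $L^{3|B|}\leq1/\epsilon'$. By (\ref{eq:entropy}) there are at most $2/\epsilon'$ of them. They can be listed in polynomial time, by listing the connected sets of the permitted sizes and adding one component at a time. By Proposition \ref{prop:peierls} and (\ref{eq:entropy}), the discarded sets contribute at most $2\epsilon'Z$.

Fix a retained set $B$. The function $\Psi^B$ is even and concave, vanishes on the unit ball, and is at least $-3dL^2$. So, for any $\epsilon''>0$, the density of $\mu_B$ is approximated within a factor $\e^{\epsilon''}$ by a positive combination of the indicators of the $O(dL^2/\epsilon'')$ convex bodies
$$
\{y\in G^B\cap2\p:\ \Psi^B(y)\geq-j\epsilon''\},\qquad j\geq1.
$$
These bodies contain the unit ball and lie in $2\p$. They have polynomial time weak membership oracles. Indeed, membership in $\p^B+[-r_0,r_0]^d$ is a linear program, $G^B$ has at most $Dd(3L)^k$ further inequalities, and $\Psi^B$ is computed by Theorem \ref{th:concave}(iv). By \cite{DFK}, we can estimate $\mu_B(\R^d)$ and sample from the normalized measure, to any inverse polynomial accuracy.

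Draw $y$ from this measure, and then a lattice point $x\in\p^B$ with probability $\kappa(y-x)/f^B(y)$. Put
$$
W=c_0^{-d}\,f^B(y)\,\e^{-\Psi^B(y)}
$$
if $x\in\p$, $B(x)=B$ and $\|y-x\|_\infty\leq r_0$, and put $W=0$ otherwise. Then $0\leq W\leq2$. By (\ref{eq:cubes}), each lattice point with $B(x)=B$ contributes exactly $1/\mu_B(\R^d)$ to the expectation of $W$. Thus
$$
Z_B=\mu_B(\R^d)\,\mathbb E\,W.
$$
We have $\mu_B(\R^d)\leq2Z/\epsilon'$. So it suffices to estimate each mass with relative error, and each expectation with additive error, a small multiple of $\epsilon^3$. This takes polynomially many samples, and taking medians controls the probability of failure.

To sample, choose a retained $B$ with probability proportional to $\mu_B(\R^d)$, draw $(y,x)$ as above, and accept $x$ with probability $W/2$. With exact masses and exact sampling, an accepted point is uniform among the lattice points for which $B(x)$ is retained, and the acceptance probability is at least a constant times $\epsilon^2$. Inverse polynomial accuracy is therefore enough here as well.
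\end{proof}

By sampling, one also obtains the normalized Riemann sum $Z^{-1}\sum_{x\in\p\cap\Z^d}h(x)$ within $\epsilon\sup|h|$, for any efficiently computable function $h$.

\begin{corollary}\label{cor:main}
For symmetric systems of degree at most $D\leq d$, the number of lattice points has a fully polynomial randomized approximation scheme in each of the following cases.

\noindent(i) The polytope contains a ball of radius $\exp(C\sqrt{\log d\,\log D})$.

\noindent(ii) The matrix is totally unimodular and the polytope contains a ball of radius $(D\log d)^C$.
\end{corollary}
\begin{proof}
For (i), Hadamard's inequality gives $\Delta_k\leq D^k$. Take $k=\lceil\sqrt{\log d/\log D}\rceil$ and $\Delta=D^k\leq d^2$. For (ii), take $k=\lceil\log d\rceil$ and $\Delta=1$.
\end{proof}

\begin{example}
Consider a connected graph with $d+1$ vertices and maximum degree $D$. An $M$-Lipschitz function is an integer function on the vertices which vanishes at a fixed vertex and changes by at most $M$ along each edge. Their number is studied for grids and random graphs in \cite{KSA}. By (ii), it can be approximated on every such graph once $M\geq(D\log d)^C$.
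\end{example}

\begin{example}
Let $A$ have nonnegative integer entries, no zero column, and degree bounded by a constant. The number of points $y\in(\frac12+\Z)^d$ satisfying $\sum_ia_{ei}(|y_i|-\frac12)\leq b_e$ for all $e$ is $2^d$ times the number of nonnegative integer solutions of $Ax\leq b$. Expanding the absolute values gives a symmetric system of bounded degree. So these solutions can be approximately counted when every $b_e$ is at least $\exp(C'\sqrt{\log d})$, where $C'$ depends only on the degree.
\end{example}

\section{Periodic terms and hardness below the threshold}

\subsection{A polytope whose count is a square wave}
Let $m\geq3$ be odd and let $\ell\geq2$. Put $w=m^{\ell-1}$ and $q=m^\ell$. For $z\in\Z$, let $R(z)$ be the number of integer solutions $(u_0,\dots,u_\ell)$ of
\begin{equation}\label{eq:chain}
|z-u_0|\leq q-\frac{w+1}2,\qquad |u_{i-1}-mu_i|\leq q\quad(1\leq i\leq\ell).
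\end{equation}
Such chains count redundant digit expansions, as do the partition functions of \cite{Rez}.

\begin{lemma}\label{lem:wave}
There is an integer $a$ with $1\leq a\leq m^{2\ell^2}$ such that $R(z)=a+1$ if $\dist(z,q\Z)>w/2$, and $R(z)=a$ otherwise.
\end{lemma}
\begin{proof}
Let $R_j(u)$ count the chains $(u_1,\dots,u_j)$ starting from $u_0=u$. Then $R_0=1$, and $R_j(u)$ is the sum of $R_{j-1}$ over the integers of $[u/m-w,\,u/m+w]$. There are $2w$ such integers, or $2w+1$ if $m$ divides $u$. By induction on $j\leq\ell$, the function $R_{j-1}$ has period $m^{j-1}$, which divides $w$, and
$$
R_j(u)=\text{const}+1_{m\mid u}\,R_{j-1}(u/m).
$$
So $R_\ell$ is the sum of a function of period $w$ and the indicator of $q\Z$.

The variable $u_0$ runs over $2q-w$ consecutive integers. This is a multiple of $w$, so the first function contributes a constant. The interval contains two multiples of $q$ if $\dist(z,q\Z)>w/2$, and one otherwise. Finally $R(z)\leq2q\cdot q^\ell\leq m^{2\ell^2}$.
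\end{proof}

\subsection{Symmetric polytopes}
We reduce from not-all-equal satisfiability, which is NP-complete \cite{Sch}. We may assume that the clauses have two or three literals and that each variable occurs at most three times. To arrange this, replace the occurrences of a variable by copies $x_1,x_2,\dots$ and add the clauses $(x_i,\neg x_{i+1})$.

\begin{theorem}\label{th:hard}
There is an absolute constant $c>0$ such that the following holds. Let $D=D(d)$ be an integer computable in time polynomial in $d$, with $12\leq D\leq d$. It is NP-hard to approximate $|\p\cap\Z^d|$ within a factor $2^{\sqrt d}$, for polytopes $\p\subset\R^d$ which are defined by a system of degree at most $D$, symmetric about the origin, and which contain a ball of radius $\exp(c\sqrt{\log d\,\log D})$.
\end{theorem}
\begin{proof}
Take a formula with $n$ variables, $n$ large, and put $d=n^{10}$. At the cost of changing $c$, we may assume $D\leq d^{1/400}$. Let $m$ be the largest odd integer with $2m+2\leq D$, and let
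$$
\ell=\Bigl\lfloor\tfrac1{10}\sqrt{\log d/\log m}\Bigr\rfloor\geq2.
$$
Then $a\leq d^{1/50}$ in Lemma \ref{lem:wave}. Choose $N=2^H$ with $d^{3/5}\leq N<2d^{3/5}$, and put $t=\lfloor w/6H\rfloor$. We build the system as follows.
\begin{enumerate}
\item For each Boolean variable $v$, take a variable $z_v$ with $|z_v|\leq w$.
\item For each clause with $j$ literals, impose $|\sum\pm z_v|\leq jw/3$, with the signs of the literals.
\item Make each $z_v$ the root of a complete binary tree of variables of depth $H$, in which a child differs from its parent by at most $t$.
\item Attach a copy of (\ref{eq:chain}) to each of the $N$ leaves of each tree, with $z$ the leaf variable.
\end{enumerate}
This uses at most $nN(\ell+3)\leq d$ variables. We reach dimension $d$ by adding variables subject only to $|x|\leq w$.

The system is symmetric and has degree at most $\max(12,2m+2)\leq D$. Every hyperplane is at distance at least $t/2$ from the origin. Since $w\geq m^{\ell/2}$ and $H=O(\log d)$, the polytope contains a ball of the stated radius.

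Let $M$ be the number of choices for the non-root tree variables and the added variables. It does not depend on the roots. Put $Z_*=M(a+1)^{nN}$. This number can be computed in polynomial time, using the recursion in Lemma \ref{lem:wave}. Note that a leaf differs from its root by at most $w/6$.

If the formula is satisfiable, set $z_v=\pm w$ according to a solution. The clause inequalities hold, and every leaf has absolute value in $[5w/6,7w/6]$. So every chain has $a+1$ solutions, and $Z\geq Z_*$.

If the formula is not satisfiable, every permitted choice of the roots has $|z_v|\leq w/3$ for some $v$, since otherwise their signs would give a solution. The $N$ leaves below this root have absolute value at most $w/2$, and their chains have only $a$ solutions. Hence
$$
Z\leq(2w+1)^n(1+1/a)^{-N}Z_*\leq d^n\,2^{-N/a}Z_*<2^{-2\sqrt d}Z_*,
$$
because $N/a\geq d^{0.58}$. An approximation within $2^{\sqrt d}$ separates the two cases.
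\end{proof}

In particular, these polytopes admit no fully polynomial randomized approximation scheme unless $\mathrm{NP}=\mathrm{RP}$.

\subsection{Polytopes without symmetry}
Theorem \ref{th:concave} holds without symmetry. What can fail is Proposition \ref{prop:peierls}: most lattice points may be pressed against a face of high codimension.

\begin{proposition}\label{prop:nonsym}
For every $\alpha<1$, it is NP-hard to approximate $|\p\cap\Z^d|$ within a factor $2$, for polytopes which are defined by a system of degree at most $12$ and contain a ball of radius $d^\alpha$.
\end{proposition}
\begin{proof}
Write a formula as above as a system of $m=O(n)$ inequalities $\la a_e,x\ra\leq b_e$ in $n$ integer variables, including $0\leq x_v\leq1$, with $|b_e|\leq3$. Replace each inequality by
$$
\la a_e,x\ra\leq b_e+z_e,\qquad z_e\geq0.
$$
Make $z_e$ the root of a complete binary tree with $N=2^H$ leaves. Require each child to be at least its parent, and each leaf to be at most $T=\lfloor N/n^2\rfloor$.

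Let $R(z)$ be the number of labelings of a tree with root value $z$. It can be computed recursively in time polynomial in $N$. For $z\geq1$, subtracting $1$ from all non-leaf labels gives each leaf one more choice. Thus $R(z-1)\geq(1+1/T)^NR(z)\geq2^{n^2}R(z)$.

If the formula is satisfiable, then $Z\geq R(0)^m$. Otherwise some $z_e$ is positive at every lattice point, and $Z\leq(2T+2)^{n+m}\,2^{-n^2}R(0)^m$.

The point with $x=0$ and with labels $(j+1)T/(H+2)$ at depth $j$ is at distance at least $\frac12(T/(H+2)-3)$ from all the hyperplanes. The dimension is $O(nN)$. It remains to take $N$ of the order of a sufficiently large fixed power of $n$.
\end{proof}

\section{Appendix. Two elementary lemmas}

\subsection{Minors and distances}
The following statements are standard consequences of Cramer's rule. The last one is a form of Hoffman's error bound.

\begin{lemma}\label{lem:linear}
In the setting of Section \ref{sec:local}, the following holds.

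\noindent(i) The space $V^\perp$ has a basis of integer vectors of length $\lesssim1$, in which the coordinates of any unit vector have absolute value at most $1$.

\noindent(ii) For any independent family of unit normals, the dual basis of their span consists of vectors of length $\lesssim1$. In particular, if $n_e\notin V$, there is a unit vector $z\in V^\perp$ with $\la n_e,z\ra\gtrsim1$.

\noindent(iii) There is a point $o$ with $\delta_e(o)\geq\sigma$ for all $e$ and $|o-y|\lesssim\sigma$.
\end{lemma}
\begin{proof}
Choose rows $a_e$ forming a basis of $V$, and a maximal invertible square submatrix $M$ of these rows. For each column $j$ outside $M$, there is a vector of $V^\perp$ whose $j$-th coordinate is $\det M$ and whose other coordinates outside $M$ vanish. Its remaining entries are minors, up to sign. This proves (i).

The entries of $M^{-1}$ are quotients of minors. So the equations defining a dual vector have a solution of length $\lesssim1$, which we project on the span. To obtain $z$, adjoin $n_e$ to a basis of normals of $V$ and normalize the last dual vector. This proves (ii).

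For (iii), let $x$ be the point of $\q$ nearest to $y$. Let $o$ be the point nearest to $x$ in the nonempty polyhedron where all $\delta_e\geq\sigma$. Then $x-o=\sum\lambda_en_e$ with $\lambda_e\geq0$, the sum being over an independent set on which $\delta_e(o)=\sigma$. By (ii), $\lambda_e\lesssim|x-o|$. Hence
$$
|x-o|^2=\sum\lambda_e(\sigma-\delta_e(x))\lesssim\sigma|x-o|.\qedhere
$$
\end{proof}

\subsection{Almost invariant log-concave laws}

\begin{lemma}\label{lem:smallball}
Let $\xi\in\R^r$ have a log-concave density which changes by at most $\eta$ in $L^1$ norm under translation by $\tau$ along each coordinate axis. Let $\zeta$ be independent of $\xi$ and uniform on $[0,\tau]^r$. Then the density $g$ of $\xi+\zeta$ is at most $(2\eta/\tau)^r$.
\end{lemma}
\begin{proof}
The function $g$ is log-concave, and $\|\partial_jg\|_1\leq\eta/\tau$ for each $j$. The Gagliardo-Nirenberg inequality gives $\|g\|_{r/(r-1)}\leq\eta/2\tau$, which settles the case $r=1$.

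For $r>1$, put $\theta=1-1/r$, and translate $g$ so that its maximum $M$ is attained at $0$. Then $g(\theta x)\geq g(x)^\theta M^{1-\theta}$, so $\int g^{1/\theta}\geq\theta^rM^{1/\theta-1}$. Thus $\|g\|_{1/\theta}\geq\theta^{r-1}M^{1/r}\geq M^{1/r}/\e$, and the lemma follows.
\end{proof}

\end{document}
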